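# Tsirelson's problem fails with two questions, or with seven binary measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that commuting-operator correlations differ from limits of finite-dimensional correlations in small, explicit Bell scenarios. Two questions with nine answers suffice, and so do seven binary questions. In the synchronous setting, ten binary questions suffice. In each of these fixed scenarios the quantum value of Bell inequalities is uncomputable. The proof uses rigid solutions of the spectral problem for star-shaped graphs to store an arbitrary synchronous game in the real coefficients of one small Bell test.

## 1. Results

Let $C_q(n,k)$ be the set of finite-dimensional quantum correlations with $n$ questions and $k$ answers per player. Let $C_{qa}(n,k)$ be its closure, and let $C_{qc}(n,k)$ be the set of commuting-operator correlations. Tsirelson's problem asks whether $C_{qa}=C_{qc}$. We study how small a scenario can be when this equality fails.

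**Previous work.**

- Ji, Natarajan, Vidick, Wright and Yuen [1] proved $C_{qa}(n,k)\ne C_{qc}(n,k)$ for some large, unspecified $n,k$. They also proved that the quantum value is uncomputable when the scenario is part of the input.
- Gao, Yu and Zhi [2] constructed an explicit separating linear system game. The preprint [3] gives a quartic in 37 self-adjoint variables witnessing the failure of Connes embedding.
- The preprint [4] studies the separation for synchronous binary correlations through moments of projections.
- Fu, Miller and Slofstra [5] proved that *exact* membership is undecidable in some sufficiently large fixed scenario.
- Other phenomena are known in small scenarios: $C_q(3,2)$ is not closed [6], and $C_{qa}(4,2)$ is not semialgebraic [7].

I have seen only excerpts of [2–4]. In particular, I cannot compare part (d) below with any numerical bound that [4] may contain. I know of no earlier separation with two questions, or with the sizes in (a) and (b).

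**Theorem 1.** We have $C_{qa}\neq C_{qc}$ in each of the following scenarios:

- **(a)** binary answers, with seven questions for Alice and six for Bob;
- **(b)** five questions and three answers per player;
- **(c)** two questions and nine answers per player;
- **(d)** synchronous correlations with ten questions and binary answers.

In each of these scenarios, no algorithm takes a rational Bell functional and outputs upper bounds converging to its maximum on $C_{qa}$. In particular, that maximum cannot be computed to a prescribed accuracy.

The number of questions in (c) is optimal, since all correlations are classical when a player has only one question. Part (d) says that Connes embedding already fails for the numbers $\tau(P_iP_j)$ of ten projections.

Theorem 1 follows from a universality theorem. Call any von Neumann algebra with a faithful normal tracial state a *$qc$-algebra*. Call it a *$qa$-algebra* if it embeds, preserving the trace, in an ultrapower of the hyperfinite II$_1$ factor. Both classes are closed under subalgebras and matrix amplifications. For a finite graph $G$ and $t\in\{qa,qc\}$, put

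$$h_G(x)=\sum_{v}\tau(x_v)-2\sum_{\{u,v\}\in E(G)}\tau(x_ux_v),\qquad \alpha_t(G)=\sup h_G(x).$$

The supremum is over families of projections $x_v$ in $t$-algebras.

**Theorem 2.** Fix one of the scenarios (a)–(d). From a finite graph $G$ and a rational $\eta>0$ one can compute a polyhedron $\mathcal P$ and an affine functional $O$, with computable real coefficients, such that

$$\Big|\max_{C_t\cap\mathcal P}O-\alpha_t(G)\Big|\le\eta\qquad\text{for both }t=qa\text{ and }t=qc.$$

**Method.** Kruglyak, Popovych and Samoilenko [8] study Hermitian operators with prescribed finite spectra and scalar sum. For Dynkin stars they build the irreducible solutions by reflections from a simplest one, and each solution is determined by its generalized dimension. We use this rigidity twice.

First, a rigid solution for $\widetilde D_4$ provides an arbitrarily long tape of projections. The digits of one real number write a program on the tape. Two further projections evaluate the $L^1$ norm of the tape's cosine transform, and such norms simulate every $h_G$.

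Second, a rigid solution for the star with arms $(r-1,r-1,1)$ lets the players generate their own questions. For $r=3$ this is the first $E_6$ representation in [8].

## 2. Preliminaries

We use three known results.

**(F1)** [9, 10] A correlation lies in $C_{qc}$ (respectively $C_{qa}$) if and only if it comes from POVMs in unital C\*-algebras $\mathfrak A,\mathfrak B$ and a state on $\mathfrak A\otimes_{\max}\mathfrak B$ (respectively $\mathfrak A\otimes_{\min}\mathfrak B$). The measurements may be taken projective. Both sets are compact and convex.

**(F2)** [11, 12] The synchronous correlations in $C_t$ are exactly those of the form $p(a,b|x,y)=\tau(E^x_aE^y_b)$, with projective measurements in a $t$-algebra. In particular, the supremum $\alpha_t(G)$ is attained.

**(F3)** [1]; see also [13]. From a Turing machine one can compute a synchronous game that has a perfect $qa$ strategy if and only if the machine halts. Some synchronous game has a perfect $qc$ strategy but no perfect $qa$ strategy.

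In (F1) we write $\psi$ for the GNS vector and $\langle T\rangle=\langle\psi,T\psi\rangle$. Bob's operators carry hats. The following lemma is the standard argument behind (F2).

**Lemma 3.** Take a $t$-strategy. Suppose self-adjoint elements $z_i\in\mathfrak A$ and $\hat z_i\in\mathfrak B$ satisfy $z_i\psi=\hat z_i\psi$. Then the state restricts to a trace $\tau$ on $\mathfrak A_0=C^*(1,z_i)$, and the GNS closure $M$ of $\mathfrak A_0$ is a $t$-algebra. For each $T\in\mathfrak A$ with $0\le T\le1$ there is $\tilde T\in M$ with $0\le\tilde T\le1$ and $\langle Tz\rangle=\tau(\tilde Tz)$ for all $z\in\mathfrak A_0$.

*Proof.* For $T\in\mathfrak A$ we have $\langle Tz_i\rangle=\langle T\hat z_i\rangle=\langle\hat z_iT\rangle=\langle z_iT\rangle$. Hence $\langle Tz\rangle=\langle zT\rangle$ for all $z\in\mathfrak A_0$, and $\tau$ is a trace. If $0\le T\le 1$, then
$$0\le\langle Tz^*z\rangle=\langle zTz^*\rangle\le\tau(z^*z),$$
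and the Radon–Nikodym theorem gives $\tilde T$.

If $t=qa$, represent $\mathfrak A$ faithfully on a Hilbert space $\mathcal K$ and extend the state to $B(\mathcal K)\otimes_{\min}\mathfrak B$. The first computation now holds for all $T\in B(\mathcal K)$. Thus $\tau$ is amenable, and $M$ is embeddable by [14, Theorem 6.2.7]. ∎

## 3. Four projections and a tape

Let $d=2D\ge4$ and $\gamma=2-1/d$. Let $\delta_0,\dots,\delta_{d-1}$ be the standard basis of $\mathbb C^d$, and set

$$\xi_n=\begin{cases}n/d&n\text{ even},\\-(n+1)/d&n\text{ odd},\end{cases}\qquad a_n=\sqrt{1-(n+1)^2/d^2}.$$

Put $X=\operatorname{diag}(\xi_n)$ and $X'=-X-1/d$. Define matrices $A,B$ as follows.

- For even $n$, $B$ acts on the span of $\delta_n,\delta_{n+1}$ as $a_n$ times the swap.
- For odd $n\le d-3$, $A$ acts on that span as $a_n$ times the swap.
- $A\delta_0=\delta_0$ and $A\delta_{d-1}=0$.

Then

$$AX=-XA,\quad A^2=1-X^2,\quad BX'=-X'B,\quad B^2=1-X'^2.\tag{1}$$

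Consequently

$$P_{1},P_2=\tfrac12(1+X\pm A),\qquad P_{3},P_4=\tfrac12(1+X'\pm B)\tag{2}$$

are projections with sum $\gamma$. Their ranks are $D,D-1,D,D$.

The rigidity of this quadruple is known [15] and has been used for self-testing [16, 17]. We include the reflection proof in the form we need.

**Lemma 4.** Let $P_1,\dots,P_4$ be projections in a tracial von Neumann algebra $M$, with $\sum P_i=\gamma$ and $\tau(P_1-P_2)=1/d$. Then $M=M_d\otimes M_0$, and the $P_i$ are the matrices (2) tensored with $1$.

*Proof.* Put $X=P_1+P_2-1$, $A=P_1-P_2$, $X'=P_3+P_4-1$ and $B=P_3-P_4$. These satisfy (1) and $X'=-X-1/d$.

The projection $v_0=P_1\wedge(1-P_2)$ has trace at least $1/d$. It satisfies $Xv_0=0$ and $Av_0=v_0$. For $n\le d-2$ define $v_{n+1}=Bv_n/a_n$ if $n$ is even, and $v_{n+1}=Av_n/a_n$ if $n$ is odd.

Induction using (1) gives $Xv_n=\xi_nv_n$ and $v_n^*v_n=v_0$. The $\xi_n$ are distinct, so the $d$ projections $v_nv_n^*$ are orthogonal. Each has trace at least $1/d$, so they sum to $1$. Thus the $v_nv_l^*$ are matrix units. By the recursion and (1), the operators $X,A,B$ have the stated matrices. ∎

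We write $\tau_0$ for the trace on $M_0$. For $1\le m<D$, let $\Pi_m$ project onto the span of $\delta_{2m-1},\delta_{2m}$. It commutes with $P_1$ and $P_2$, and both $\Pi_mP_1$ and $\Pi_mP_2$ have rank one.

**Lemma 5 (the tape).** In $M_d\otimes M_0$, let $p_1$ be a projection and $p_2$ a positive contraction. The conditions

$$\tau(p_1(1-P_1))=\tau(p_2(1-P_2))=\tau(p_2(P_1-p_1))=\tau((P_2-p_2)p_1)=\tau(p_1-p_2)=0$$

hold if and only if there are projections $b_1,\dots,b_{D-1}\in M_0$ with

$$p_i=\sum_m\Pi_mP_i\otimes b_m\qquad(i=1,2).\tag{3}$$

*Proof.* That (3) implies the conditions is immediate.

Conversely, two positive elements whose product has trace zero have product zero. The first two conditions therefore give $p_i\le P_i$. The next two then give $P_2p_1=p_2p_1=p_2P_1$. Hence $P_1P_2P_1p_1=P_1p_2P_1$ is self-adjoint, so $p_1$ commutes with $P_1P_2P_1=P_1X^2$.

On the range of $P_1$, the matrix $P_1X^2$ has the simple eigenvalues $(2m/d)^2$, $0\le m<D$. It follows that
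$$p_1=\delta_0\delta_0^*\otimes b_0+\sum_{m\ge1}\Pi_mP_1\otimes b_m$$
for projections $b_m$.

The matrix $P_2P_1P_2=P_2X^2$ is invertible on the range of $P_2$. So the equation $p_2P_1=P_2p_1$ determines $p_2$, and gives (3) for $i=2$. The last condition gives $b_0=0$. ∎

Next we read the tape. Put $Y=P_1+P_3-1$ and $W_0=P_1-P_3$. Lemma 4, applied to the matrices $(P_4,P_2,P_1,P_3)$, shows that $Y$ has the simple eigenvalues $\pm1/d,\pm3/d,\dots,\pm(d-1)/d$. Choose real unit eigenvectors $\nu_y$ with $W_0\nu_y=\sqrt{1-y^2}\,\nu_{-y}$. Define

$$L_d(b)=\sum_{y\in\operatorname{spec}Y}\tau_0\Big|\sum_m\langle\nu_y,\Pi_m(1+X)W_0\nu_y\rangle\, b_m\Big|.$$

The matrix $\Pi_m(1+X)W_0$ has trace norm at most $2$. Therefore

$$|L_d(b)-L_d(b')|\le2\sum_m\tau_0|b_m-b_m'|.\tag{4}$$

**Lemma 6.** Assume (3). The maximum of $d\,\tau\big((p_1+p_2)(Q-Q')\big)$ over projections $Q,Q'\in M_d\otimes M_0$ with $Q+Q'=P_1+P_3$ is $L_d(b)$.

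*Proof.* Such pairs are exactly $\frac12(1+Y\pm W)$, where $W=W^*$, $WY=-YW$ and $W^2=1-Y^2$. Equivalently,

$$W=\sum_y\sqrt{1-y^2}\,\nu_{-y}\nu_y^*\otimes u_y,$$

with unitaries $u_y\in M_0$ satisfying $u_{-y}=u_y^*$.

We have $p_1+p_2=\sum_m\Pi_m(1+X)\otimes b_m$. The quantity to be maximized is therefore $\sum_y\tau_0(T_yu_y)$, where $T_y$ is the operator inside the absolute value in $L_d$. Since $T_y=T_y^*=T_{-y}$, the maximum is attained at $u_y=\operatorname{sign}T_y$, with $\operatorname{sign}0=1$. ∎

Write $\mathbb E_\theta$ for the average over $[0,2\pi]$, and put

$$L(b)=\mathbb E_\theta\,\tau_0\Big|\sum_mb_m\cos m\theta\Big|.$$

**Lemma 7.** Fix $m_0$. Then $L_d(b)\to L(b)$ as $d\to\infty$, uniformly over all $M_0$ and all sequences of projections with $b_m=0$ for $m>m_0$.

*Proof.* The matrix $Y=\frac12(A+B)-\frac1{2d}$ is tridiagonal with nonzero off-diagonal entries. Hence $\nu_y(n)=\nu_y(0)\pi_{n,d}(y)$, where the polynomials $\pi_{n,d}$ come from its three-term recurrence. Let $\mu_d$ be the spectral measure of $Y$ at $\delta_0$. Then

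$$L_d(b)=\int\tau_0\Big|\sum_m k_{m,d}(y)b_m\Big|\,d\mu_d(y),\qquad k_{m,d}=\sum_{n,l\le 2m+1}\big(\Pi_m(1+X)W_0\big)_{nl}\,\pi_{n,d}\,\pi_{l,d}.$$

As $d\to\infty$, the matrices $X,X'$ tend entrywise to $0$, and each $a_n$ tends to $1$. The limit of $Y$ is multiplication by $y=\cos\varphi$ in the orthonormal basis $\sqrt{2/\pi}\,c_n$ of $L^2(0,\pi)$, where $c_n=\cos\big((n+\frac12)\varphi\big)$.

The moments of $\mu_d$ thus converge, and $\mu_d$ tends weakly to the image $\mu$ of $\frac2\pi c_0^2\,d\varphi$. Also $\pi_{n,d}(\cos\varphi)\to c_n/c_0$. So $k_{m,d}$ converges coefficientwise to a polynomial $k_m$ with

$$c_0^2\,k_m(\cos\varphi)=\tfrac12c_{2m-1}(c_{2m}-c_{2m-2})+\tfrac12c_{2m}(c_{2m-1}-c_{2m+1})=\sin^2\varphi\,\cos4m\varphi .$$

The limiting integral is

$$\frac2\pi\int_0^\pi\sin^2\varphi\;\tau_0\Big|\sum_mb_m\cos4m\varphi\Big|\,d\varphi.$$

This equals $L(b)$, because the trace factor has period $\pi/2$ and $\sin^2\varphi+\sin^2(\varphi+\pi/2)=1$. The error is at most

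$$\sum_{m\le m_0}\Big(\|k_{m,d}-k_m\|_\infty+\|k_m'\|_\infty\,\mathcal W_1(\mu_d,\mu)\Big),$$

where the norms are taken on $[-1,1]$ and $\mathcal W_1$ is the Wasserstein distance. This bound is independent of $b$ and tends to zero. ∎

To write a program on the tape we need rapidly increasing weights. For $\varepsilon>0$ put

$$H=X-\varepsilon(A+B)=P_1+P_2-1-\varepsilon(P_1-P_2+P_3-P_4).$$

By Perron–Frobenius, its lowest eigenvalue $\lambda_0$ is simple and has a positive unit eigenvector $\zeta$. Set $w_m=\langle\zeta,\Pi_mP_1\zeta\rangle$.

**Lemma 8.** For fixed $d$ we have $w_m>0$, and $w_m/w_{m+1}\to0$ as $\varepsilon\to0$.

*Proof.* We have $\lambda_0\to-1$. For $n\le d-2$, with $\zeta_{-1}=0$,

$$\big(H_{nn}-\lambda_0-\varepsilon a_{n-1}\zeta_{n-1}/\zeta_n\big)\zeta_n=\varepsilon a_n\zeta_{n+1}.$$

Here $H_{nn}-\lambda_0\to1+\xi_n>0$, so induction gives $\zeta_n/\zeta_{n+1}\to0$. The $2\times2$ block of $\Pi_mP_1$ has positive entries independent of $\varepsilon$. Thus $w_m>0$, and $w_m/\zeta_{2m}^2$ has a positive finite limit. ∎

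We shall also use the following identity for projections $e,p$:

$$\tau\big((e+p-1)_+\big)=\tau\big(\sqrt{epe}\big).\tag{5}$$

To prove it, let $T$ be the column with entries $e,p$, so that $T^*T=e+p$. The function $(s-1)_+$ has the same unnormalized trace on $T^*T$ and on $TT^*$. On the range of $e\oplus p$, the operator $TT^*-1$ is off-diagonal with entries $ep$ and $pe$. Its positive part therefore has trace $\tau|pe|$.

## 4. Cosine polynomials simulate every graph

Let $x=(x_1,\dots,x_N)$ be projections, and let $U$ be a finite nonempty set of integers greater than $N$. Let $b(x,U)$ be the sequence with $b_m=x_m$ for $m\le N$, with $b_m=1$ for $m\in U$, and with $b_m=0$ otherwise. The set $U$ is the program.

**Proposition 9.** From $G$ and $\eta>0$ one can compute $N$, $U$, $a>0$, $\lambda$ and $\beta$ such that, for both $t$,

$$\Big|\sup_x\Big(aL(b(x,U))+\lambda\sum_{n\le N}\tau(x_n)+\beta\Big)-\alpha_t(G)\Big|\le\eta,$$

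where $x$ ranges over projections in $t$-algebras.

*Proof.* Let $G$ have vertices $1,\dots,k$. Put $n_v=2^k+2^v$, $N=2^{k+1}$ and $K=4N$. Call the integers $n_v$ *active* and the other integers in $[1,N]$ *inactive*. Define

$$S=\{|n_u-n_v|:\{u,v\}\in E(G)\}\cup\{K-n:n\text{ inactive}\},$$

$$\rho(\theta)=\sum_{s\in S}\cos s\theta,\qquad g(\theta)=\sum_{n\le N}x_n\cos n\theta+\cos K\theta,$$

$$h(x)=\sum_{n\le N}\tau(x_n)-4\,\mathbb E_\theta\big[\rho(\theta)\,\tau(g(\theta)^2)\big].$$

**Step 1: $\sup h=\alpha_t(G)$.** Put $x_K=1$. Then

$$4\,\mathbb E_\theta[\rho\,\tau(g^2)]=\sum_{n,l\in\{1,\dots,N,K\}}\big(1_S(|n-l|)+1_S(n+l)\big)\tau(x_nx_l),$$

and every term is nonnegative. Distinct pairs of active integers have distinct differences, all below $N$. The numbers $n_u+n_v$, $K\pm n_v$ and $2K$ are not in $S$. So the terms of $h$ without an inactive index add up to $h_G(x_{n_1},\dots,x_{n_k})$.

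An inactive $n$ contributes $\tau(x_n)$ to the first sum in $h$, and $-2\tau(x_n)$ through its pairing with $K$. Thus $h\le h_G$, with equality when the inactive projections vanish.

Let $\mathcal F$ be the set of uniform limits of functionals $aL(b(x,U))+\lambda\sum\tau(x_n)+\beta$ with $a>0$. Here uniformity is over all $x$ in all tracial algebras. The set $\mathcal F$ is closed under uniform limits, positive scaling, and addition of $\lambda\sum\tau(x_n)+\beta$. It remains to show that $h\in\mathcal F$.

**Step 2: lacunary frequencies become independent angles.** For integers $R\ge4$ and $r\ge1$ put

$$F(\theta,\phi)=\sum_{j=1}^r\Big[\sum_{i=1}^R\cos\phi_{ji}+\sum_{s\in S}\big(\cos\phi'_{js}+\cos(\phi'_{js}+s\theta)\big)\Big].$$

There are $I=r(R+|S|)$ angles. Substitute $\Lambda\theta,\Lambda^2\theta,\dots,\Lambda^I\theta$ for them, where $\Lambda>2K$ is an integer. Then $F$ becomes a sum of cosines with distinct frequencies above $K$. Let $U$ consist of these frequencies together with $K$. We get $L(b(x,U))=\mathbb E_\theta\,\tau|g+F|$.

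A fixed nonzero integer polynomial does not vanish at large $\Lambda$. By Weyl's criterion, the law of $(\theta,\Lambda\theta,\dots,\Lambda^I\theta)$ therefore tends to Haar measure on the torus. The functions $(\theta,\phi)\mapsto\tau|g+F|$ have a Lipschitz constant independent of $x$. Hence

$$\mathbb E_\theta\mathbb E_\phi\,\tau|g(\theta)+F(\theta,\phi)|\in\mathcal F .$$

**Step 3: a central limit.** For fixed $\theta$, the variable $F$ is a sum of $r$ independent copies of a bounded symmetric variable. Its variance is $v(\theta)=V+\rho(\theta)\ge2$, where $V=R/2+|S|$. Let $\chi_\theta$ be the characteristic function of one copy. The identity $|z|=\frac2\pi\int_0^\infty(1-\cos uz)u^{-2}\,du$ gives, for real $z$,

$$\sqrt r\,\big(\mathbb E_\phi|F+z|-\mathbb E_\phi|F|\big)=\frac2\pi\int_0^\infty\chi_\theta(u/\sqrt r)^r\;\frac{r\big(1-\cos(uz/\sqrt r)\big)}{u^2}\,du.$$

The characteristic function of $\cos\phi$ is the Bessel function $J_0$. It satisfies $J_0(u)=1-u^2/4+O(u^4)$ near zero, $|J_0(u)|<1$ for $u\ne0$, and $J_0(u)=O(|u|^{-1/2})$ at infinity. So for some absolute constant $\kappa_0>0$,
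$$|\chi_\theta(u)|\le J_0(u)^4\le(1+\kappa_0u^2)^{-1}.$$

The integrand is therefore dominated by $\frac12z^2(1+\kappa_0u^2)^{-1}$. For each $u$ it tends to $\frac12z^2e^{-v(\theta)u^2/2}$, uniformly in $\theta$ and $|z|\le N+1$. It follows that, uniformly on that set,

$$\sqrt{2\pi r}\,\big(\mathbb E_\phi|F+z|-\mathbb E_\phi|F|\big)\longrightarrow z^2/\sqrt{v(\theta)}.$$

Since $\|g(\theta)\|\le N+1$, functional calculus gives $\mathbb E_\theta[v^{-1/2}\tau(g^2)]\in\mathcal F$.

**Step 4: large variance.** As $R\to\infty$, we have $2V^{3/2}(V+\rho)^{-1/2}-2V\to-\rho$ uniformly. Also $\mathbb E_\theta\tau(g^2)=\frac12\big(1+\sum_{n\le N}\tau(x_n)\big)$. Thus $-\mathbb E_\theta[\rho\,\tau(g^2)]\in\mathcal F$, and so $h\in\mathcal F$.

**Effectivity.** Choose $R$, then $r$, then $\Lambda$. The errors in Steps 4 and 3 are bounded by known multiples of sup norms of explicit scalar functions on compact sets. The error in Step 2 is bounded by a known multiple of a Wasserstein distance between explicit measures. These bounds are computable and tend to zero, so suitable parameters can be found by exhaustive search. ∎

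## 5. The Bell test

We now prove Theorem 2 for (a), (b) and (d). Take the data of Proposition 9 with error $\eta/3$. By Lemma 7, choose $d=2D$ with $D>\max U$ and

$$a\,|L_d(b(x,U))-L(b(x,U))|\le\eta/3\quad\text{for all }x.$$

Put

$$c=\sum_{m\in U}w_m,\qquad\sigma=\sum_{m\le N}w_m,\qquad w=w_{N+1}.$$

By Lemma 8, choose $\varepsilon$ so small that

$$\sum_{l<m}w_l<\frac{w_m}2\ \text{ for all }m,\qquad(2a+|\lambda|)\,2^D\,\frac{9\sigma^2}{w^2}<\frac\eta3.\tag{6}$$

Both choices are effective. Note that $c\ge w$.

The players' binary measurements are given by the following projections.

- Alice: $P_1,\ P_2,\ P_3,\ p_1,\ p_2,\ Q',\ e$.
- Bob: $\hat P_1,\ \hat P_3,\ \hat P_4,\ \hat p_1,\ \hat Q,\ \hat f$.

Abbreviate $\hat P_2=\gamma-\hat P_1-\hat P_3-\hat P_4$. Define $\hat H$ from the $\hat P_i$ by the formula for $H$. Let $\mathcal P$ be given by these conditions:

**(C1)** $\|(z-\hat z)\psi\|^2=0$ for $z=P_1,P_3,p_1$.

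**(C2)** $\|(P_1+P_2+P_3+\hat P_4-\gamma)\psi\|^2=\|(P_1+P_3-Q'-\hat Q)\psi\|^2=0$, and $\langle P_1-P_2\rangle=1/d$.

**(C3)** $\langle p_1(1-\hat P_1)\rangle=\langle p_2(1-\hat P_2)\rangle=\langle p_2(\hat P_1-\hat p_1)\rangle=\langle(P_2-p_2)\hat p_1\rangle=\langle p_1-p_2\rangle=0$.

**(C4)** $\langle e\rangle=1/d$ and $\langle e(\hat H-\lambda_0)\rangle=0$.

**(C5)** $d\langle e\hat p_1\rangle-2d\sqrt c\,\langle(e+p_1-1)\hat f\rangle+c\le\sigma^2/(4c)$.

These are affine conditions on the correlation. Only (C2) needs comment. When it is expanded, each product of two distinct projections of Alice contains $P_1$ or $P_3$. By (C1), we may replace that factor by Bob's copy.

The objective is

$$O=ad\,\big\langle(p_1+p_2)(2\hat Q-\hat P_1-\hat P_3)\big\rangle+\lambda\big(d\langle p_1\rangle-|U|\big)+\beta.$$

### Lower bound

Let $x$ be projections in a $t$-algebra $M_0$, and put $b=b(x,U)$. In $M_d\otimes M_0$ take the following ten projections:

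- $P_1,\dots,P_4$ from (2);
- $p_1,p_2$ from (3);
- an optimal pair $Q,Q'$ from Lemma 6;
- $e=\zeta\zeta^*\otimes1$ and $f=1_{(0,\infty)}(e+p_1-1)$.

By (F2) they define a synchronous correlation in $C_t$. Its restriction to the questions above satisfies (C1)–(C4).

We have $ep_1e=\zeta\zeta^*\otimes C$, where $C=\sum_m w_mb_m$. By (5), the left side of (C5) equals $\tau_0((\sqrt C-\sqrt c)^2)$. Since $c\le C\le c+\sigma$, condition (C5) holds.

The objective equals $aL_d(b)+\lambda\sum_{n\le N}\tau_0(x_n)+\beta$. Taking the supremum over $x$ gives $\max O\ge\alpha_t(G)-2\eta/3$.

### Upper bound

Take any projective $t$-strategy satisfying (C1)–(C5).

**Recovering the tape.** Put $P_4=\gamma-P_1-P_2-P_3$ and $Q=P_1+P_3-Q'$. By (C1) and (C2), Lemma 3 applies to $P_1,P_2,P_3,p_1,Q'$. It gives a $t$-algebra $M$.

The element $P_4$ is a projection in $M$, because $(P_4^2-P_4)\psi=(\hat P_4^2-\hat P_4)\psi=0$. The same holds for $Q$. Lemma 4 gives $M=M_d\otimes M_0$, and $M_0$ is a $t$-algebra.

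By (C3), Lemma 5 applies to $p_1$ and $\tilde p_2$ and gives projections $b_m\in M_0$. Lemma 6 then yields

$$O\le aL_d(b)+\lambda\Big(\sum_m\tau_0(b_m)-|U|\Big)+\beta.\tag{7}$$

**Identifying $e$.** We have $H\psi=\hat H\psi$. So the spectral measure of $\hat H$ in $\psi$ is the eigenvalue distribution of the matrix $H$. Decompose $\psi=\sum_s\psi_s$ into the corresponding eigenvectors of $\hat H$.

Since $e$ commutes with $\hat H$, condition (C4) gives $\sum_s(s-\lambda_0)\|e\psi_s\|^2=0$. Hence $e\psi=e\psi_{\lambda_0}$. Both $e\psi$ and $\psi_{\lambda_0}$ have squared norm $1/d$, so they are equal. Thus $e\psi=e_0\psi$, where $e_0$ is a real polynomial in $H$ whose image in $M$ is $\zeta\zeta^*\otimes1$.

Put $C=\sum_m w_mb_m$. The self-adjoint operator $e_0+p_1-1$ commutes with $\hat f$. By (5),

$$\langle(e+p_1-1)\hat f\rangle\le\tau\big((e_0+p_1-1)_+\big)=\tau_0(\sqrt C)/d.$$

Also $d\langle e\hat p_1\rangle=\tau_0(C)$. Therefore (C5) implies

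$$\tau_0\big((\sqrt C-\sqrt c)^2\big)\le\sigma^2/(4c).\tag{8}$$

**Recovering the program.** Let $E$ be the spectral projection of $C$ for the interval $(c-w/2,c+w/2)$. For $s\ge0$ outside this interval, $|\sqrt s-\sqrt c|\ge w/(6\sqrt c)$. So (8) gives

$$\kappa:=\tau_0(1-E)\le9\sigma^2/w^2.$$

For $m>N$, let $r_m=1-b_m$ if $m\in U$, and $r_m=b_m$ otherwise. These are projections, and

$$C-c=\sum_{m\le N}w_mb_m+\sum_{m>N}\pm w_mr_m.$$

We claim that, for every $m>N$,

$$r_m\wedge E\wedge\bigwedge_{l>m}(1-r_l)=0.$$

Suppose a unit vector lay in the range of this meet. Its expectation of $C-c$ would have modulus at least $w_m-\sum_{l<m}w_l>w/2$. This is impossible in the range of $E$.

The claim gives $\tau_0(r_m)\le\kappa+\sum_{l>m}\tau_0(r_l)$. Downward induction yields

$$\sum_{m>N}\tau_0(r_m)\le2^D\kappa.$$

Set $x=(b_1,\dots,b_N)$. By (4) and (6), replacing $b$ by $b(x,U)$ changes the right side of (7) by at most $\eta/3$. Replacing $L_d$ by $L$ changes it by at most another $\eta/3$. Proposition 9 now gives $O\le\alpha_t(G)+\eta$. This proves Theorem 2(a).

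### Scenarios (b) and (d)

For (d), restrict a synchronous ten-question correlation to the questions in (a), and pull back $\mathcal P$ and $O$. The upper bound still holds. The lower bound was constructed from ten projections, so it holds too.

For (b), note that $p_i\le P_i$ in the lower-bound construction. The pair $p_i,P_i$ can thus be read from the single measurement $(p_i,\,P_i-p_i,\,1-P_i)$. Make this replacement for $i=1,2$ on Alice's side and for $i=1$ on Bob's side. Each player then has five questions, with answer counts

$$(3,3,2,2,2)\quad\text{and}\quad(3,2,2,2,2).\tag{9}$$

Coarse-graining maps $C_t$ for this scenario into $C_t$ for scenario (a). Pulling back $\mathcal P$ and $O$ again preserves both bounds. Here and below, we pad with unused answers by requiring them to have probability zero. This proves Theorem 2(b) and (d). ∎

## 6. Two questions suffice

We now let the players obtain their questions by measuring a certified state. That general idea is the introspection of Natarajan and Wright [18]. A single rigid operator relation implements it exactly with two settings.

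**Proposition 10.** Let both players have questions $0,\dots,r$, where $r\ge2$, with answer counts $k_i$ for Alice and $l_j$ for Bob. Consider the two-question scenario with answer counts

$$(k_0+1,\ k_1+\dots+k_r)\quad\text{and}\quad(l_0+1,\ l_1+\dots+l_r).$$

There is a computable injective affine map $\Theta$ between the no-signalling correlations of these scenarios such that $p\in C_t$ if and only if $\Theta(p)\in C_t$, for each $t\in\{q,qa,qc\}$.

*Proof.* Let $Z=\operatorname{diag}(z_1,\dots,z_r)$ with $z_i=i$, and let $u_1,\dots,u_r$ be the standard basis. Put $\omega=r^{-1/2}\sum u_i$ and

$$Z'=Z+\omega\omega^*.$$

The eigenvalues $z'_j$ of $Z'$ strictly interlace the $z_i$. Let $u'_j$ be real unit eigenvectors for them. Set $u_0=u_0'=\omega$, $\omega_i=\langle\omega,u_i\rangle$ and $\omega'_j=\langle\omega,u'_j\rangle$. These numbers are nonzero, and

$$(z'_j-z_i)\langle u_i,u'_j\rangle=\omega_i\omega'_j\qquad(i,j\ge1).\tag{10}$$

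Alice's first new question has answers $(0,a)$ and one extra answer $\bot$. Her second has answers $(i,a)$ with $i\ge1$. Bob's questions are analogous. Define $\Theta(p)$ by

$$\Pr\big((i,a),(j,b)\big)=r^{-1}\langle u_i,u'_j\rangle^2\,p(a,b|i,j)\qquad(0\le i,j\le r),$$

with marginals $p(a|i)/r$ and $p(b|j)/r$. The marginals determine the entries involving $\bot$. All the overlaps are nonzero, so $\Theta$ is injective.

If $p\in C_t$, add a maximally entangled state on $\mathbb C^r\otimes\mathbb C^r$ to a strategy for $p$. Tensor Alice's effects for question $i$ with $u_iu_i^*$, and Bob's effects for question $j$ with $u'_j{u'_j}^*$. This realizes $\Theta(p)$.

Conversely, let projections $F_{ia},\hat G_{jb}$ and a vector $\psi$ realize $\Theta(p)$. Put

$$F_i=\sum_aF_{ia},\quad\hat G_j=\sum_b\hat G_{jb},\quad Z=\sum_{i\ge1}z_iF_i,\quad\hat Z'=\sum_{j\ge1}z'_j\hat G_j.$$

The correlations of the $F_i$ and $\hat G_j$ are those of the matrix model. In particular, $F_0\psi=\hat G_0\psi$. The number $\|(Z+F_0-\hat Z')\psi\|^2$ is then determined by those correlations, so it vanishes as it does in the model:

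$$F_0\psi=(\hat Z'-Z)\psi.\tag{11}$$

Apply Lemma 3 to $Z$ and $F_0$. In the resulting tracial algebra, $Z'=Z+F_0$ has spectral projections $G_j$ at the points $z'_j$. All of $F_0,F_i,G_j$ have trace $1/r$.

From $G_j=(z'_j-Z)^{-1}F_0G_j$ we see that $F_0G_j$ has right support $G_j$. By equality of traces, its left support is $F_0$. Multiplying the identity on the left by $F_0$ therefore gives $F_0(z'_j-Z)^{-1}F_0=F_0$. That is,

$$\sum_{i\ge1}\frac{F_0F_iF_0}{z'_j-z_i}=F_0\qquad(1\le j\le r).$$

The Cauchy matrix $\big((z'_j-z_i)^{-1}\big)$ is invertible, and the matrix model solves the same system. Hence $F_0F_iF_0=\omega_i^2F_0$. The same argument, starting from $F_i=(Z'-z_i)^{-1}F_0F_i$, gives $F_0G_jF_0=\omega_j'^2F_0$.

Let $\psi'=\sqrt r\,F_0\psi=\sqrt r\,\hat G_0\psi$. By the preceding identities, this unit vector is fixed by each of

$$T_i=F_0F_iF_0/\omega_i^2\quad\text{and}\quad\hat T_j=\hat G_0\hat G_j\hat G_0/\omega_j'^2\qquad(0\le i,j\le r).$$

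With $\ell(s)=\max(1,s)^{-1/2}$, define

$$A^i_a=\omega_i^{-2}\,\ell(T_i)F_0F_{ia}F_0\,\ell(T_i).$$

These positive operators sum to $\min(T_i,1)$. The defect $1-\min(T_i,1)$ kills $\psi'$, and we add it to one answer to obtain a POVM. Define $\hat B^j_b$ in the same way. Then

$$\langle\psi',A^i_a\hat B^j_b\psi'\rangle=\frac{r\,\|F_{ia}\hat G_{jb}F_0\psi\|^2}{\omega_i^2\,\omega_j'^2}=p(a,b|i,j).$$

For $i,j\ge1$, the last equality follows from (10) and (11). For $i=0$ or $j=0$, it follows from $F_{ia}\hat G_{jb}F_0\psi=F_{ia}\hat G_{jb}\psi$.

The new strategy uses the same algebras in the same representation. Hence $p\in C_t$. ∎

Apply Proposition 10 with $r=4$ to scenario (9). The new answer counts are $(4,9)$ and $(4,8)$. Transporting $\mathcal P$ and $O$ by $\Theta$ proves Theorem 2(c).

As a by-product, the case $r=2$ and the non-closure of $C_q(3,2)$ in [6] show that $C_q(2,4)$ is not closed.

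## 7. Proof of Theorem 1

Given a synchronous game with question set $\mathcal X$, form its usual game graph $G$, as in [19]. The vertices are the pairs $(i,a)$ for which answering $(a,a)$ to $(i,i)$ wins. Two distinct vertices are adjacent if they form a losing pair in either order.

Put $s_i=\sum_ax_{(i,a)}$. Let $E'$ be the set of edges joining different questions. Then

$$h_G(x)=|\mathcal X|-\sum_{i\in\mathcal X}\tau\big((1-s_i)^2\big)-2\sum_{\{u,v\}\in E'}\tau(x_ux_v).$$

So $\alpha_t(G)\le|\mathcal X|$. By (F2), equality holds exactly when the game has a perfect $t$-strategy.

**Separation.** By (F3), some graph has $\alpha_{qa}(G)<\alpha_{qc}(G)$. Apply Theorem 2 with $\eta$ less than half the difference. This gives $C_{qa}\ne C_{qc}$ in each of the four scenarios.

**Uncomputability.** Suppose an algorithm as in Theorem 1 existed in one of the scenarios. Running it on all rational functionals would enumerate rational half-spaces whose intersection is $C_{qa}$.

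Given a Turing machine, construct the graph $G$ of the game in (F3). By Theorem 2, the machine fails to halt if and only if, for some rational $\eta>0$,

$$C_{qa}\cap\mathcal P\cap\{O\ge|\mathcal X|-\eta\}=\varnothing.\tag{12}$$

On the unit cube, an affine inequality with computable coefficients is equivalent to a computable sequence of rational affine inequalities. So we can enumerate rational inequalities defining the set in (12). By compactness, that set is empty exactly when finitely many of them are inconsistent on the cube, which linear programming detects.

Running these tests for all $\eta$ in parallel would enumerate the non-halting machines. This is impossible. ∎

**What remains open.** The sizes of the scenarios are explicit, but we do not give a numerical separating inequality, and the gaps from this construction are very small. Apart from the two questions in (c), we do not claim that the sizes are minimal. Equality holds for two binary questions by Jordan's lemma, and for three synchronous binary questions by [20]. The least possible values therefore lie in these ranges:

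| Quantity | Range |
|---|---|
| Binary questions per player | 3 to 7 |
| Answers, with two questions per player | 3 to 9 |
| Synchronous binary questions | 4 to 10 |

## References

1. Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, *MIP\*=RE*, arXiv:2001.04383.
2. Gao, Yu, Zhi, *An explicit counterexample to Tsirelson's problem via a linear system game*, arXiv:2610.10248.
3. *Explicit polynomial counterexamples to Connes' embedding conjecture*, arXiv:2610.01536.
4. *Separating quantum models in the synchronous Tsirelson problem*, arXiv:2612.09484.
5. H. Fu, C. Miller, W. Slofstra, *The membership problem for constant-sized quantum correlations is undecidable*, arXiv:2101.11087.
6. J. Pauwels, *The quantum supremum of the $I_{3322}$ Bell inequality is not attained in finite dimension*, arXiv:2608.29734. See also arXiv:2609.05555 and arXiv:2609.06038.
7. M. Gao, Z. Ji, C. Liu, *Quantum behaviors are not semialgebraic*, arXiv:2609.18865.
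8. S. Kruglyak, S. Popovych, Yu. Samoilenko, *The spectral problem and \*-representations of algebras associated with Dynkin graphs*, arXiv, July 2004.
9. T. Fritz, *Tsirelson's problem and Kirchberg's conjecture*, Rev. Math. Phys. 24 (2012).
10. M. Junge et al., *Connes' embedding problem and Tsirelson's problem*, J. Math. Phys. 52 (2011).
11. V. Paulsen, S. Severini, D. Stahlke, I. Todorov, A. Winter, *Estimating quantum chromatic numbers*, J. Funct. Anal. 270 (2016).
12. S.-J. Kim, V. Paulsen, C. Schafhauser, *A synchronous game for binary constraint systems*, J. Math. Phys. 59 (2018).
13. H. Mousavi, S. Nezhadi, H. Yuen, *Nonlocal games, compression theorems, and the arithmetical hierarchy*, arXiv:2110.04651.
14. N. Brown, N. Ozawa, *C\*-Algebras and Finite-Dimensional Approximations*, AMS, 2008.
15. S. Kruglyak, V. Rabanovich, Yu. Samoilenko, *On sums of projections*, Funct. Anal. Appl. 36 (2002).
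16. L. Mančinska, J. Prakash, C. Schafhauser, *Constant-sized robust self-tests for states and measurements of unbounded dimension*, arXiv:2103.01729.
17. J. Volčič, *Constant-sized self-tests for maximally entangled states and single projective measurements*, Quantum 8, 1292 (2024).
18. A. Natarajan, J. Wright, *NEEXP is contained in MIP\**, FOCS 2019.
19. L. Mančinska, D. Roberson, A. Varvitsiotis, *On deciding the existence of perfect entangled strategies for nonlocal games*, Chicago J. Theoret. Comput. Sci. (2016).
20. T. Russell, *Two-outcome synchronous correlation sets and Connes' embedding problem*, Quantum Inf. Comput. 20 (2020).
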